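# Osserman's theorem fails for surfaces with quasiconformal Gauss map

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1977 L. Simon asked whether a complete surface in $\mathbb R^3$ whose Gauss map is quasiconformal and omits an open set must be a plane. We show that the answer is no. There are smooth immersed counterexamples with bounded curvature and with distortion arbitrarily close to $1$. With larger distortion, any cap smaller than a hemisphere can be omitted. This is sharp: without any curvature bound, a complete surface whose Gauss map is quasiconformal and omits an open hemisphere is a plane.

## 1. Introduction

Unless stated otherwise, surfaces are smooth, connected, oriented, without boundary, and immersed in $\mathbb R^3$. We write $N$ for the Gauss map, $\kappa_1,\kappa_2$ for the principal curvatures, and $K=\kappa_1\kappa_2$. For $Q\ge1$, a surface is **$Q$-quasiminimal** if
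$$\kappa_1^2+\kappa_2^2\le-(Q+Q^{-1})\,\kappa_1\kappa_2. \tag{1}$$
Thus at each point either both principal curvatures vanish, or $Q^{-1}\le-\kappa_1/\kappa_2\le Q$. Equivalently, $N$ is an orientation-reversing $Q$-quasiconformal map, not necessarily injective. The case $Q=1$ is that of minimal surfaces. Complete surfaces with orientation-preserving quasiconformal Gauss map are planes or compact convex surfaces [FGM, §2.2], so (1) is the only case at issue.

Osserman [O] proved that a complete minimal surface whose Gauss map omits an open set is a plane. Fujimoto [F] showed that five omitted points suffice. The following question goes back to Simon [S, §5]. We use the formulation of Fernández, Gálvez and Mira [FGM, §1], who call it a long-standing open problem.

> Are planes the only complete surfaces in $\mathbb R^3$ with quasiconformal Gauss map whose Gauss image omits an open subset of $\mathbb S^2$?

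### Previous results

The known results give a positive answer under additional hypotheses.

- Simon [S] treated entire graphs.
- Hoy [H1] treated surfaces with Gauss image in a hemisphere and $Q<3$. In [H2] he allowed any omitted open set, under a growth condition on the total curvature.
- Chen, Liu and Ru [CLR] treated quasiconformal harmonic immersions.
- Fernández, Gálvez and Mira [FGM, Theorem A] treated every $Q$, assuming that the Gauss image lies in a hemisphere and the second fundamental form is bounded.

### New results

**Theorem A.**

1. For every $Q>1$ there is a complete, simply connected, nonflat $Q$-quasiminimal surface with bounded second fundamental form whose Gauss map omits a spherical cap.
2. For every $\rho<\pi/2$ there is such a surface, for some $Q=Q(\rho)$, whose Gauss map omits a cap of radius $\rho$.

**Theorem B.** For every $Q\ge1$ there is $\varepsilon>0$ such that every complete $Q$-quasiminimal surface with $N_3\ge-\varepsilon$ is a plane.

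Theorem A answers the question in the negative. Theorem B removes both the restriction on $Q$ in [H1] and the curvature bound in [FGM], and it goes slightly beyond the hemisphere.

**Corollary C.** Let $\varrho(Q)$ be the supremum of the radii of caps omitted by Gauss maps of complete nonflat $Q$-quasiminimal surfaces. Then $0<\varrho(Q)<\pi/2$ for all $Q>1$, and
$$\lim_{Q\downarrow1}\varrho(Q)=0,\qquad \lim_{Q\to\infty}\varrho(Q)=\frac\pi2 .$$

Our examples are immersed, as in the setting of [O] and [FGM]. We make no claim about embedded examples.

### Method

Our starting point is an idea in the work of Li and Su [LS] on the degenerate Weyl problem for convex surfaces. Pinching of the principal curvatures is a scale-invariant Beltrami condition. It therefore gives uniform control after rescaling, however small the curvature becomes. We apply this principle to saddle surfaces in the rescaling step of §4.

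For Theorem B, Beltrami estimates at the natural scale replace the curvature bound. For Theorem A we verify pinching on infinitely many strips that cover shrinking annuli of the sphere. On each strip the rescaled surface is close to a homogeneous minimal surface, while the curvature tends to zero as the normal approaches the omitted cap.

## 2. Surfaces parametrized by their normal

Write $w=t+i\theta$ and $\tau=\tanh t$, and put
$$n(w)=\Big(\frac{\cos\theta}{\cosh t},\ \frac{\sin\theta}{\cosh t},\ \tanh t\Big),\qquad |dn|=\frac{|dw|}{\cosh t}.$$
For a real function $h(w)$, the map with support function $h$ is
$$X_h=hn+\cosh^2t\,(h_tn_t+h_\theta n_\theta).$$
It satisfies $\langle dX_h,n\rangle=0$ and $\langle dX_h,dn\rangle=B[h]$, where $B[h]$ is the spherical Hessian of $h$ plus $h$ times the spherical metric. In the coordinates $(t,\theta)$,
$$B[h]=\begin{pmatrix}h_{tt}+\tau h_t+(1-\tau^2)h& h_{t\theta}+\tau h_\theta\\ h_{t\theta}+\tau h_\theta& h_{\theta\theta}-\tau h_t+(1-\tau^2)h\end{pmatrix}. \tag{2}$$
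We extend $B$ linearly to complex functions, and $\|\cdot\|$ denotes the operator norm of this matrix. Fix $Q>1$ and set $\mu=(Q-1)/(Q+1)$.

**Lemma 1.** Let $h$ be real and let $\phi$ be a nowhere zero complex function with
$$\|B[h]-\operatorname{Re}(\phi\,dw^2)\|\le\mu|\phi|.$$
Then $X_h$ is a $Q$-quasiminimal immersion with normal $n$, and $|dX_h|\ge(1-\mu)|\phi||dw|$.

*Proof.* The eigenvalues of $\operatorname{Re}(\phi\,dw^2)$ are $\pm|\phi|$. Hence those of $B[h]$ have opposite signs and moduli in $[(1-\mu)|\phi|,(1+\mu)|\phi|]$. Since $n$ is conformal, $|dX_h(v)|=\cosh t\,|B[h]v|$, and the principal curvatures are a common multiple of the reciprocals of these eigenvalues. ∎

We also use the Weierstrass representation. Let $w$ be a holomorphic function and $\eta$ a nowhere zero holomorphic $1$-form on a Riemann surface. The $\mathbb R^3$-valued form
$$\Theta=\operatorname{Re}\big((-\sinh w,\ i\cosh w,\ 1)\,\eta\big) \tag{3}$$
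is closed. Its local primitives are minimal immersions with normal $n(w)$ and length element $\cosh t\,|\eta|$. Moreover $\langle\Theta,dn\rangle=\operatorname{Re}(\eta\,dw)$. So wherever $w$ is a coordinate,
$$B[h]=\operatorname{Re}(\eta\,dw)\quad\Longrightarrow\quad dX_h=\Theta. \tag{4}$$

For real $p\notin\{0,\pm1\}$ define
$$h_p=e^{pw}\,\frac{p-\tau}{p^3-p}=\frac{e^{pw}}{2p}\Big(\frac{1-\tau}{p-1}+\frac{1+\tau}{p+1}\Big). \tag{5}$$
Substitution in (2) gives $B[h_p]=e^{pw}dw^2$. The functions $\operatorname{Re}h_p$ are support functions of Bour's classical minimal surfaces.

For a complex function $\chi=\chi(t)$, formula (2) gives
$$\|B[\chi h]-\chi B[h]\|\le|\chi''||h|+|\chi'|\,\big(2|h_t|+|h_\theta|+|h|\big). \tag{6}$$

The next lemma says that the size of a Bour surface can be changed at an exponential rate with little distortion.

**Lemma 2.** Let $k>0$, $k\ne1$. At points where $1-\tanh t\le|k-1|$,
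$$\|B[\chi h_k]-\chi e^{kw}dw^2\|\le e^{kt}\Big(\frac{2|\chi''|}{k^2}+\frac{6|\chi'|}{k}\Big).$$

*Proof.* At such points $|k-\tau|\le2|k-1|$ and $1-\tau^2\le2|k-1|$. Therefore
$$|h_k|\le\frac{2e^{kt}}{k(k+1)},\qquad|\partial_\theta h_k|\le\frac{2e^{kt}}{k+1},\qquad|\partial_th_k|\le\frac{2e^{kt}}{k}.$$
Insert these bounds in (6). ∎

## 3. Proof of Theorem A

We join countably many explicit minimal surfaces along strips, in the pattern of a tree. Their sizes are prescribed so as to make the result complete. Adjacent sizes then fail to match, and Lemma 2 absorbs the mismatch.

### 3.1. Parameters

We shall first choose a transcendental $\lambda\in(1,1.1)$ close to $1$, and then a large $M\ge1$. Positive constants $c,C$ may depend on $\lambda$, but **not on $M$** or on any index.

Put
$$k_l=\lambda^{\,l-3/2}\qquad(l\ge-2).$$
Then $k_l>1/2$ and $k_l\ne1$, and $k_l<1$ exactly when $l\le1$. Choose $t_0>0$ with $1-\tanh t_0\le\min_l|k_l-1|$, and define
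$$t_{j+1}=t_j+\frac M{k_j}\quad(j\ge0),\qquad T=\lim_{j\to\infty}t_j<\infty.$$
Lemma 2 applies to every $k_l$ on $\{t\ge t_0\}$.

### 3.2. Junctions

Let $Y$ be the universal cover of $\mathbb C\setminus\{0,1\}$, with projection $\zeta$. Fix branches of $\log\zeta$ and $\log(1-\zeta)$ on $Y$, and set
$$\xi=\log\big(4\zeta(1-\zeta)\big),\qquad\text{so that}\quad(1-2\zeta)^2=1-e^\xi.$$
The map $4\zeta(1-\zeta)$ is proper of degree two from $\mathbb C\setminus\{0,1\}$ to $\mathbb C\setminus\{0\}$. Hence $\xi:Y\to\mathbb C$ is a branched covering, with simple branch points over $2\pi i\mathbb Z$.

Call $\{\operatorname{Re}\xi=0\}$ the *spine*, and call the components of its complement *wings*. The spine is the preimage of the lemniscate $|4\zeta(1-\zeta)|=1$. The complement of this lemniscate consists of three punctured discs, around $0$, $1$ and $\infty$, and each wing is a universal cover of one of them. The map $\xi$ sends each wing over $0$ or $1$ bijectively onto $\{\operatorname{Re}\xi<0\}$, and each wing over $\infty$ bijectively onto $\{\operatorname{Re}\xi>0\}$.

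For a *level* $j\ge0$ and a sign $s=\pm1$, put
$$\omega=k_{j-2s}+k_{j+s}-2k_{j-s},\qquad\alpha=\frac{k_{j-2s}}\omega,\qquad\beta=\frac{k_{j+s}}\omega.$$
With $x=\lambda^s$ we have $\omega=k_{j-2s}(x-1)(x^2+x-1)$. So $\omega$ has sign $s$, we have $ck_j\le|\omega|\le Ck_j$, and $\alpha,\beta$ do not depend on $j$. Note that $(\alpha+\beta-1)/2=k_{j-s}/\omega$.

The *junction* $J_{j,s}$ is $Y$ with the Weierstrass data
$$w=t_j+\frac\xi\omega,\qquad\eta=e^{Mj}\zeta^{\alpha-1}(1-\zeta)^{\beta-1}d\zeta=e^{Mj}\,\frac{\zeta^\alpha(1-\zeta)^\beta}{1-2\zeta}\,d\xi. \tag{7}$$
The form $\eta$ has no zeros. Thus the junction is an immersed minimal surface, also at the branch points of $w$.

The function $w$ identifies each wing with a half-plane $\{\sigma(t-t_j)>0\}$, where $\sigma=\pm1$ is the *direction* of the wing. We also assign to each wing an *index* $l$ and a *target* $l+2\sigma$:

| wing over | direction $\sigma$ | index $l$ | target $l+2\sigma$ |
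|---|---|---|---|
| $0$ | $-s$ | $j-2s$ | $j-4s$ |
| $1$ | $-s$ | $j+s$ | $j-s$ |
| $\infty$ | $s$ | $j-s$ | $j+s$ |

**Lemma 3.** Consider a wing of $J_{j,s}$ with direction $\sigma$ and index $l$. Put $k=k_l$ and $q=e^{-\sigma|\omega|(w-t_j)/2}$. On this wing,
$$\eta=Ae^{kw}U(q)\,dw,\qquad c\le\frac{|A|e^{kt_j}}{k\,e^{Mj}}\le C. \tag{8}$$
Here $A$ is a constant, $U$ is holomorphic and zero-free in the unit disc, $U(0)=1$, and $U$ belongs to a finite set depending only on $\lambda$.

Moreover $\Theta=dX_h$ with $h=\operatorname{Re}(Ah_k+r)$, where $r$ is smooth and, if $M$ is large,
$$k^2|r|+k\big(|r_t|+|r_\theta|\big)+\|B[r]\|\le Ce^{-cM}|A|e^{kt}\qquad\text{for }|t-t_j|\ge\frac M{10k}. \tag{9}$$

*Proof.* Over $0$ we have $q=e^{\xi/2}$ and $1-2\zeta=\sqrt{1-q^2}$. The functions $\zeta/q^2$, $1-\zeta$ and $1-2\zeta$ are holomorphic and zero-free in $|q|<1$. Wings over $1$ are symmetric. Over $\infty$ we have $q=e^{-\xi/2}$ and $q(1-2\zeta)=\pm i\sqrt{1-q^2}$. There the functions $q\zeta$, $q(1-\zeta)$ and $q(1-2\zeta)$ are holomorphic and zero-free in $|q|<1$.

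By (7), it follows that $\eta=e^{Mj}A_0e^{\gamma\xi}U(q)\,d\xi$, where $\gamma$ is $\alpha$, $\beta$ or $(\alpha+\beta-1)/2$ respectively. In each case $\gamma\omega=k$. Since $\alpha$ and $\beta$ are real, a change of branch has modulus one. So there are only finitely many possibilities for $|A_0|$ and $U$. This proves (8).

We next claim that
$$|p|,\ |p-1|,\ |p+1|\ \ge\ ck\qquad\text{for all }p\in\mathcal P:=k+\tfrac\omega2\mathbb Z. \tag{10}$$
Each $p\in\mathcal P$ is the value at $\sqrt\lambda$ of a Laurent polynomial with rational coefficients. This polynomial has only odd powers and takes the value $1$ at $1$, so it is nonconstant. Since $\lambda$ is transcendental, $p\notin\{0,\pm1\}$.

The progression $\mathcal P/k$ does not depend on $j$, so $\operatorname{dist}(0,\mathcal P)\ge ck$. Consequently $\operatorname{dist}(\pm1,\mathcal P)\ge ck-1\ge ck/2$ for all but finitely many $j$. For the remaining $j$ these distances are positive. This proves (10).

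By (5), (10) and $k>1/2$,
$$k^2|h_p|+k\big(|\partial_th_p|+|\partial_\theta h_p|\big)+\|B[h_p]\|\le Ce^{pt}\qquad(p\in\mathcal P).$$
Write $U=1+\sum_{m\ge1}a_mq^m$. Cauchy's estimate gives $|a_m|\le C2^m$. Put $p_m=k-m\sigma|\omega|/2\in\mathcal P$ and
$$r=A\sum_{m\ge1}a_m\,e^{(k-p_m)t_j}\,h_{p_m}.$$
The series of $U$ converges for $|q|<1$, so this series converges locally uniformly on the wing with all derivatives. We get $B[Ah_k+r]=\eta\,dw$, and (4) applies.

Finally, the left side of (9) is at most $C|A|e^{kt}\sum_{m\ge1}(2|q|)^m$, and $|q|\le e^{-cM}$ in the stated range. ∎

### 3.3. The tree of junctions

Start with one copy of $J_{0,-1}$. Treat each of its wings by the following rule. Suppose the wing belongs to a junction of level $j$ and has direction $\sigma$, index $l$ and target $j'=l+2\sigma$.

- If $j'<0$, leave the wing unchanged and call it *terminal*. In this case $\sigma=-1$, $j\le3$ and $l\le1$. In particular $k_l<1$.
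- If $j'\ge0$, take a new copy of $J_{j',\sigma}$ and choose one of its wings over $0$. By the table, that wing has direction $-\sigma$ and the same index $l$. Truncate both wings to the open strip between the lines $t=t_j$ and $t=t_{j'}$. Identify the two strips by means of $w$.

Apply the same rule to all other wings of the new junctions, and continue inductively.

The result is a connected Riemann surface $\Sigma$. It is the union of countably many spines, strips and terminal wings, and each strip is bordered by one spine on each side. The functions $w$ fit together to give a nonconstant holomorphic map
$$w:\Sigma\to\mathbb H:=\{t<T\}.$$

We need the following property.

**(∗)** *Every $w_*\in\mathbb H$ is the centre of a closed disc $\Delta\subset\mathbb H$ such that all components of $w^{-1}(\Delta)$ are compact.*

Choose $\Delta$ to meet no line $t=t_j$, except possibly one through $w_*$. In that case also require that it contain no branch value of $J_{j,1}$ or $J_{j,-1}$ other than $w_*$. A component that meets a spine lies in the corresponding truncated junction. It is a disc mapped onto $\Delta$ with degree one or two. Any other component lies in a strip or a terminal wing, and is a copy of $\Delta$. This proves (∗).

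### 3.4. Interpolation on the strips

Consider a strip $\{t_a<t<t_b\}$ of index $l$. Put $k=k_l$ and $L=t_b-t_a$. The table shows that $l-2\le a<b\le l+2$. For $a\le m<b$ we therefore have
$$k(t_{m+1}-t_m)=M\lambda^{l-m}\in[M\lambda^{-1},M\lambda^2].$$
Summing over $m$,
$$\frac M2\le kL\le5M,\qquad|kL-M(b-a)|\le4M(\lambda^2-1). \tag{11}$$

Let $(A_-,r_-)$ and $(A_+,r_+)$ be given by Lemma 3 for the adjacent junctions of levels $a$ and $b$. Write $A_+/A_-=e^D$ with $|\operatorname{Im}D|\le\pi$. By (8), $|\operatorname{Re}D-M(b-a)+kL|\le C$. Hence
$$\frac{|D|}M\le\delta:=4(\lambda^2-1)+\frac CM. \tag{12}$$

Fix a smooth $\psi:\mathbb R\to[0,1]$ with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$. Let $u=5(t-t_a)/L\in(0,5)$, so that $du/dt\le10k/M$. Define
$$\chi=e^{D\psi(u-2)},\qquad\phi=A_-\chi e^{kw},$$
$$h=\operatorname{Re}\Big(A_-\chi h_k+\big(1-\psi(u-1)\big)r_-+\psi(u-3)\,r_+\Big).$$
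There are three kinds of region.

*The regions $u\le1$ and $u\ge4$.* Here $dX_h$ equals the form $\Theta$ of the junction of level $a$, respectively $b$.

*The regions $1\le u\le2$ and $3\le u\le4$.* Here $\phi=A_-e^{kw}$, respectively $\phi=A_+e^{kw}$. Estimate (9) applies because $L/5\ge M/(10k)$. Together with (6) it gives
$$\|B[h]-\operatorname{Re}(\phi\,dw^2)\|\le Ce^{-cM}|\phi|.$$

*The region $2\le u\le3$.* Here $h=\operatorname{Re}(A_-\chi h_k)$. Lemma 2 and (12) give
$$\|B[h]-\operatorname{Re}(\phi\,dw^2)\|\le C_0(\delta+\delta^2)|\phi|,$$
where $C_0$ depends only on $\psi$.

We now fix the parameters. Choose $\delta_0>0$ with $C_0(\delta_0+\delta_0^2)\le\mu$. Choose $\lambda$ with $4(\lambda^2-1)\le\delta_0/2$. Then choose $M$ so large that (9) holds, $\delta\le\delta_0$, and $Ce^{-cM}\le\mu$. Lemma 1 then applies on the part $1\le u\le4$ of every strip.

The forms $dX_h$ on the strips and $\Theta$ elsewhere define a smooth closed $\mathbb R^3$-valued form $\Omega$ on $\Sigma$. Its local primitives are $Q$-quasiminimal immersions with normal $n\circ w$.

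### 3.5. Completeness

From now on $c'>0$ may also depend on $M$. We claim that
$$|\Omega|\ge c'\,\frac{|dw|}{T-t}\qquad\text{on }\Sigma. \tag{13}$$

First consider the unmodified part of a junction of level $j$. By (11), its spine and truncated wings lie in $\{|\operatorname{Re}\xi|\le CM\}$. On this set $\zeta$ ranges over a compact subset of $\mathbb C\setminus\{0,1\}$ that is independent of $j$. So (7) gives
$$|\Omega|\ge|\eta|\ge c'|d\xi|\ge c'k_j|dw|.$$
At these points $t\le t_{j+4}$, so $T-t\ge M/k_{j+4}$. This gives (13).

Next consider the modified part of a strip. By (8) and (12), $|\phi|\ge cke^{-|D|}\ge c'k$. Also $T-t\ge M/k_{l+2}$. So (13) follows from Lemma 1.

It remains to consider the parts of terminal wings where $|\operatorname{Re}\xi|>CM$. There $j\le3$, and $|q|$ is bounded away from $1$. By (8),
$$|\Omega|\ge c'e^{kt}\cosh t\,|dw|\ge c'e^{(k-1)t}|dw|\ge c'|dw|,$$
because $k<1$ and $t\le t_3$. Since $T-t\ge T-t_3>0$, this completes the proof of (13).

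Now let $\gamma:[0,1)\to\Sigma$ be a path of finite length. By (13), $w\circ\gamma$ has finite hyperbolic length in $\mathbb H$, so it converges to some $w_*\in\mathbb H$. By (∗), $\gamma$ eventually stays in a compact set. Hence $\Sigma$ is complete.

On the universal cover of $\Sigma$, the form $\Omega$ has a primitive $X$. This is a complete $Q$-quasiminimal immersion. Its Gauss map $N=n\circ w$ is nonconstant and satisfies
$$N_3<\tanh T<1.$$
By (13),
$$|dN|\le\frac{T-t}{c'\cosh t}\,|dX|,$$
so the second fundamental form is bounded. This proves part 1.

### 3.6. Large caps

Apply the map $(x,y,z)\mapsto(x,y,\Lambda z)$ with $\Lambda>1$. The new metric lies between the old one and $\Lambda^2$ times the old one. The second fundamental form is multiplied by a function with values in $[1,\Lambda]$. So the new surface is complete, has bounded curvature, and is $\Lambda^2Q$-quasiminimal.

Its normal is a positive multiple of $(N_1,N_2,N_3/\Lambda)$. It therefore omits the cap about the north pole of radius $\pi/2-\arctan(\Lambda^{-1}\sinh T)$. This radius tends to $\pi/2$ as $\Lambda\to\infty$, which proves part 2. ∎

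## 4. Proof of Theorem B

Write $\nu=N_3$ and let $B(p,R)$ denote an intrinsic ball. Suppose the theorem fails for some $Q$. Then there are complete nonflat $Q$-quasiminimal surfaces $\Sigma_m$ with $\nu\ge-1/m$. Passing to universal covers, we assume that they are simply connected.

### Step 1. A nonflat limit

Call a $C^1$ immersed surface *tame at $p$* if a neighbourhood of $p$ is a graph over the disc of radius $1/4$ in its tangent plane, with graphing function $f\in W^{2,2}_{\rm loc}$ such that $|Df|\le1/5$ and $f_x-if_y$ is $2Q$-quasiregular.

We use three standard facts about uniformly bounded planar quasiregular maps with a fixed distortion bound [AIM, Chapters 3 and 5]:

- they satisfy uniform interior $C^{0,\alpha}$ and $W^{1,2}$ estimates;
- their locally uniform limits are quasiregular with the same bound;
- each is either constant, or open and discrete.

Consider pointed complete surfaces that are tame on balls about their base points, with radii tending to infinity. After translations, a subsequence converges in the pointed $C^1$ sense to a connected complete immersed surface that is tame everywhere. This follows from Arzelà–Ascoli in the graph charts and the usual patching of charts, as in [Pe, Chapter 11]. On a connected tame surface, $N$ is either constant or open.

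On $\Sigma_m$ define the natural scale
$$r(p)=\sup\{R:\ \operatorname{diam}N(B(p,R))\le1/10\}.$$
This function is positive, finite and $1$-Lipschitz. There is a point $p_m$ with $r\ge r(p_m)/2$ on $B(p_m,m\,r(p_m))$. Otherwise, repeatedly moving to a point that violates this inequality would produce a Cauchy sequence along which $r\to0$, contradicting completeness.

Rescale so that $r(p_m)=1$. By (1), $\Sigma_m$ is tame on $B(p_m,m)$. Let $(S,p_\infty)$ be a subsequential limit. The Gauss image of $\overline B(p_\infty,1)$ has diameter $1/10$, so $N$ is open on $S$. Since $\nu\ge0$ on $S$, it follows that
$$\nu>0\quad\text{on }S.$$

We also have the following property.

**(P)** *If $q_i\in S$ and $\nu(q_i)\to0$, then $\operatorname{diam}N(B(q_i,R))\to0$ for every $R$.*

Indeed, any subsequential limit of $(S,q_i)$ has $\nu\ge0$, with equality at its base point. Its Gauss map is not open, so it is constant.

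### Step 2. The limit is a graph

The projection $P=(x,y):S\to\mathbb R^2$ is a local diffeomorphism. We show that it is injective. The monotonicity argument in (c) below is adapted from [HRS] and [FGM].

Write $a\sim b$ if some path from $a$ to $b$ projects to an affinely parametrized segment, possibly constant. Each point is related to all nearby points. If $\sim$ is transitive, then all points are related by connectedness, and $P$ is injective.

So let $o\sim a$ and $o\sim b$. If the three projections are collinear, uniqueness of lifts gives $a\sim b$. Otherwise, consider the triangle that they span and its homothetic copies centred at $P(o)$, with ratios in $(0,1]$. Take the supremum of the ratios for which $P$ has a continuous section through $o$ over the copy. Let $\Delta$ be the copy with this ratio, and let $I$ be its side opposite $P(o)$.

We have a section $F$ over $\Delta\setminus I$. It extends to neighbourhoods of the endpoints of $I$, because the other two sides have lifts. It suffices to show that $F$ extends near every point of $I$. For then it extends to a neighbourhood of $\Delta$, so the ratio is $1$ and $a\sim b$.

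Suppose that $F$ does not extend near some interior point of $I$. Choose horizontal coordinates in which this point is the origin, $I\subset\{y=0\}$, and $\Delta\subset\{y\le0\}$. Put $\gamma(y)=F(0,y)$ for small $y<0$.

**(a)** *$\nu(\gamma(y))\to0$ as $y\uparrow0$.*

Otherwise, tameness and the uniform continuity of $N$ give sections of $P$ through $\gamma(y_i)$ over discs of a fixed radius centred at $(0,y_i)$, with $y_i\uparrow0$. These would extend $F$ near the origin.

**(b)** *$N(\gamma(y))$ tends to $e_2$ or to $-e_2$.*

By (P), the horizontal curve of $S$ through $\gamma(y)$ is $C^1$-close, on any fixed length, to a segment perpendicular to $N(\gamma(y))$. Suppose that along a sequence these segments converge to one that is transverse to $I$. Then a fixed initial length of one half of each curve projects into $\Delta\setminus I$. By uniqueness of lifts, it lies in the image of $F$. In the limit we obtain an interior point of $\Delta$ at which $\nu\circ F=0$, which is impossible.

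**(c)** *Contradiction.*

By (a), $\gamma$ has no limit point in $S$, so it has infinite length. It lies in the plane $x=0$ and satisfies $dz/dy=-N_2/\nu$. By (a) and (b), $z$ is eventually monotone and unbounded along $\gamma$. Assume $z\to+\infty$; the other case is symmetric.

Fix $R$ larger than the length of $I$. By (P) and (b), neighbourhoods of the points of $\gamma$ fit together into a $C^1$ graph
$$y=g(x,z),\qquad|x|\le R,\quad z\ge z_0.$$
On this graph $g\to0$ and $\nu\to0$ uniformly as $z\to\infty$. The derivative $g_z=-\nu/N_2$ never vanishes, and it is positive along $\gamma$. Hence $g_z>0$ everywhere, and so $g<0$.

Choose an interior point $(x_1,0)$ of $I$, close to an endpoint, near which $F$ extends. For large $z$, the curve $x\mapsto(x,g(x,z))$, with $x$ between $0$ and $x_1$, lies in $\Delta\setminus I$. Its lift starting on $\gamma$ is therefore given by $F$. Letting $z\to\infty$ gives $\nu(F(x_1,0))=0$, a contradiction.

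Thus $P$ is injective. It is $1$-Lipschitz with Jacobian $\nu$, so $\int_{B(p_\infty,R)}\nu\le\pi R^2$ for every $R$. Consequently, for each fixed $R$ and all large $m$,
$$\nu>0\ \text{ on }\overline B(p_m,R),\qquad\int_{B(p_m,R)}\nu\,dA\le4R^2. \tag{14}$$

### Step 3. The limit is flat

We return to the smooth surfaces $\Sigma_m$. On the open upper hemisphere, with height $\nu$ and longitude $\theta$, the form $\vartheta=(1-\nu)\,d\theta$ is smooth and has norm at most $1$. Its differential is the area form, and $d(\vartheta/\nu)=\nu^{-2}d\vartheta$.

By (1), $K\le0$ and $\|dN\|\le\sqrt{Q|K|}$. Let $\varphi$ be Lipschitz with compact support in $\{\nu>0\}\subset\Sigma_m$. Stokes' theorem applied to $\varphi^2N^*(\vartheta/\nu)$ gives
$$\int\varphi^2\frac{|K|}{\nu^2}\le2\sqrt Q\int|\varphi||\nabla\varphi|\frac{|K|^{1/2}}\nu .$$
By Cauchy–Schwarz,
$$\int\varphi^2\frac{|K|}{\nu^2}\le4Q\int|\nabla\varphi|^2. \tag{15}$$
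Now apply Stokes' theorem to $\varphi^2N^*\vartheta$, and then use Cauchy–Schwarz and (15):
$$\int\varphi^2|K|\le2\sqrt Q\int|\varphi||\nabla\varphi||K|^{1/2}\le4Q\Big(\int|\nabla\varphi|^2\Big)^{1/2}\Big(\int\nu^2|\nabla\varphi|^2\Big)^{1/2}. \tag{16}$$

Fix $R\ge10$ and take $m$ so large that (14) holds. Let $\rho$ be the distance from $p_m$, and write $B_\rho=B(p_m,\rho)$. Since $\Sigma_m$ is complete and simply connected with $K\le0$, the length $\ell(\rho)$ of $\partial B_\rho$ satisfies
$$\ell'(\rho)=2\pi+\int_{B_\rho}|K|.$$
In particular $\operatorname{Area}(B_\rho)/\rho^2$ is nondecreasing.

Following Pogorelov [Po], take $\varphi=(1-\rho/R)_+$, and put $a=\operatorname{Area}(B_R)/R^2$. Two integrations by parts give $\int\varphi^2|K|=2a-2\pi$. By (14) and (16),
$$2a-2\pi\le8Q\sqrt a.$$
Hence $\operatorname{Area}(B_\rho)\le C_Q\rho^2$ for all $\rho\le R$, where $C_Q$ depends only on $Q$.

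Finally, use (15) with $\varphi=1$ on $B_3$, $\varphi=\log(R/\rho)/\log(R/3)$ on $B_R\setminus B_3$, and $\varphi=0$ elsewhere. The area bound gives
$$\limsup_{m\to\infty}\int_{B(p_m,3)}|K|\le\frac{C_Q'}{\log R}.$$
Since $R$ is arbitrary, (1) yields $\int_{B(p_m,3)}|dN|^2\to0$. Thus $N$ is constant on $B(p_\infty,2)$, contradicting Step 1. ∎

## 5. Proof of Corollary C

Theorems A and B give $0<\varrho(Q)<\pi/2$ for $Q>1$. Since $\varrho$ is nondecreasing, part 2 of Theorem A gives the limit as $Q\to\infty$.

Suppose that $\varrho(Q)$ does not tend to $0$ as $Q\downarrow1$. After rotations, there are complete nonflat $Q_m$-quasiminimal surfaces, with $Q_m\to1$, whose Gauss maps omit one fixed open cap. The rescaling in Step 1 of §4 gives a complete tame limit whose Gauss map is nonconstant and omits that cap.

By (1), the mean curvatures satisfy $|H_m|\le(Q_m-1)|dN_m|$. The interior $W^{1,2}$ estimate then shows that $H_m\to0$ in $L^2_{\rm loc}$. So the local graphs of the limit are $C^{1,\alpha}$ weak solutions of the minimal surface equation, and hence smooth. This contradicts Osserman's theorem [O]. ∎
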